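\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\Gamma}
\newcommand{\bG}{\overline{\Gamma}}
\newcommand{\dG}{\partial\Gamma}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Ec}{\mathcal E}
\newcommand{\CAT}{\mathrm{CAT}(-1)}

\title[Counting and conformal dimension]{Error terms for counting in hyperbolic groups and conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F67, 37D40, 30L10}
\keywords{Hyperbolic groups, orbital counting, error terms, conformal dimension}

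\begin{document}

\begin{abstract}
We find the optimal exponent in the error term for counting with respect to strongly hyperbolic metrics, on every hyperbolic group that is not virtually free. It is $1/(h-Q)$, where $h$ is the growth rate and $Q$ is the conformal dimension of the boundary. We then bound the error in the prime geodesic theorem for compact locally $\CAT$ spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed negatively curved manifold and let $\G=\pi_1(M)$ act on its universal cover. Margulis \cite{Mar} proved that the number $N(T)$ of orbit points in a ball of radius $T$ is asymptotic to $Ce^{hT}$, and that the number $\pi(T)$ of oriented primitive closed geodesics of length at most $T$ is asymptotic to $e^{hT}/hT$. In this smooth setting one has exponentially small relative errors: see \cite{PS1} for closed geodesics on surfaces and \cite{Wu} for recent work in all dimensions.

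The asymptotics themselves do not need smoothness. Roblin \cite{Rob} extended them to $\CAT$ spaces, and Cantrell \cite{Can} extended the first to strongly hyperbolic metrics on hyperbolic groups. Both assume that the length spectrum is non-arithmetic, which holds for all strongly hyperbolic metrics unless the group is virtually free \cite{GMM,Can}. Much less is known about the errors. If two translation lengths have a Diophantine ratio, then
\begin{equation}\label{eq.error}
N(T)=Ce^{hT}\bigl(1+O(T^{-\alpha})\bigr)
\end{equation}
for some unspecified $\alpha>0$ \cite[Theorem 1.1]{Can}; see \cite{PS2} for the corresponding result for hyperbolic flows. This leaves the question of which error term is forced by the geometry alone. We answer it for every hyperbolic group that is not virtually free.

\subsection{Strongly hyperbolic metrics}
Let $\G$ be a non-elementary hyperbolic group with identity $o$. For a left-invariant metric $d$ on $\G$ we write
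\[
|x|=d(o,x),\qquad (x|y)_z=\tfrac12\bigl(d(z,x)+d(z,y)-d(x,y)\bigr),\qquad (x|y)=(x|y)_o .
\]
We put $N(T)=\#\{x\in\G:|x|\le T\}$ and call $h=\lim T^{-1}\log N(T)$ the \emph{growth rate}.

\begin{definition}
A left-invariant metric that is quasi-isometric to a word metric is \emph{strongly hyperbolic} if there is $L\ge1$ such that
\begin{equation}\label{eq.sh}
\bigl|e^{-(z|x)}-e^{-(z|y)}\bigr|\le Le^{-(x|y)}\qquad\text{for all }x,y,z\in\G .
\end{equation}
\end{definition}

Like the curvature bound $-1$, this inequality involves a choice of scale. It is preserved when $d$ is multiplied by a constant in $(0,1]$. If $d$ is strongly hyperbolic with parameter $\epsilon$ in the sense of Nica and \v Spakula \cite{NS}, then $\epsilon d$ satisfies \eqref{eq.sh} with $L=1$. By \cite{NS}, the examples include orbit metrics of free geometric actions on $\CAT$ spaces. After rescaling they also include Mineyev's metric \cite{Min} and the Green metrics of finitely supported symmetric random walks.

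Let $Q$ denote the \emph{Ahlfors regular conformal dimension} of the boundary $\dG$. This is the infimum of the Hausdorff dimensions of the Ahlfors regular metrics that are quasisymmetric to a visual metric. It is a quasi-isometry invariant of $\G$ which originates in work of Pansu \cite{Pan}. Every strongly hyperbolic metric has $h\ge Q$. If $\G$ is not virtually free, then $\dG$ is not totally disconnected \cite{KB}, and so $Q\ge1$.

\begin{theorem}\label{thm.count}
Let $\G$ be a hyperbolic group that is not virtually free, and let $d$ be a strongly hyperbolic metric on $\G$ with growth rate $h$. Then there is $C>0$ such that
\[
N(T)=Ce^{hT}\bigl(1+O(T^{-\alpha})\bigr)\qquad\text{for every }\ \alpha<\frac1{h-Q}.
\]
If $h=Q$, this holds for every $\alpha>0$.
\end{theorem}

There is no group, and no growth rate, for which this exponent can be increased.

\begin{theorem}\label{thm.sharp}
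Let $\G$ be a hyperbolic group that is not virtually free. Let $h>Q$ and $\alpha>1/(h-Q)$. Then there are a strongly hyperbolic metric on $\G$ with growth rate $h$, and $c>0$, such that
\[
\#\{x\in\G:|x|=T\}\ge c\,e^{hT}T^{-\alpha}
\]
for an unbounded set of values of $T$.
\end{theorem}

Write $\alpha(d)$ for the supremum of the exponents for which \eqref{eq.error} holds. A jump of $N$ is at most twice the error, so we obtain the following.

\begin{corollary}
For $\G$ as above and every $h>Q$,
\[
\inf\{\alpha(d): d\text{ is strongly hyperbolic with growth rate }h\}=\frac1{h-Q}.
\]
In particular this infimum is a quasi-isometry invariant of $\G$, and it determines $Q$.
\end{corollary}

The estimates behind Theorem \ref{thm.count} also count closed geodesics. Let $\mathrm{Li}(x)=\int_2^x dt/\log t$.

\begin{theorem}\label{thm.pgt}
Let $M$ be a compact, geodesic, locally $\CAT$ space whose fundamental group $\G$ is not free. Let $h$ be the growth rate of an orbit in the universal cover. Then
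\[
\pi(T)=\mathrm{Li}(e^{hT})\bigl(1+O(T^{-\alpha})\bigr)\qquad\text{for every }\ \alpha<\frac1{h-Q}.
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm.sharp} shows in passing that $Q$ is the infimum of the growth rates of strongly hyperbolic metrics; compare the hyperbolic dimension of \cite{Min}. We do not claim that the metrics in that theorem come from $\CAT$ spaces.
\end{remark}

\subsection{Ideas in the proof}
The error in \eqref{eq.error} depends on how closely the poles of the Poincar\'e series $\sum_x e^{-s|x|}$ approach the line $\Re s=h$. A pole near $h+ib$ forces $b$ times the cross-ratio to lie near $2\pi\mathbb Z$ on most of the boundary. This principle is due to Dolgopyat \cite{Dol}, who used it to prove rapid mixing when the range of the temporal distance function has positive box dimension; see also \cite{Mel}. It yields polynomial bounds but does not identify the exponent.

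To find the exponent we measure the exceptional set. Every chain of definite diameter in $\dG$ crosses this set about $|b|$ times. The description of $Q$ by combinatorial modulus \cite{Car} then shows that the set contains about $|b|^{Q}$ disjoint balls of radius $1/|b|$, and so has measure at least about $|b|^{Q-h}$. We turn this into a pole-free region of the same width, using a transfer operator built from a sphere of radius comparable to $\log|b|$. No symbolic coding is needed. The operator is the sum of a finite rank part and a small remainder. Such splittings go back to Hofbauer and Keller \cite{HK}, and are applied to Poincar\'e series in \cite{CP}.

For Theorem \ref{thm.sharp} we use the modulus in the opposite direction. As in \cite{KL,Car}, we multiply nearly optimal weights across scales. Combined with an averaging scheme like that of \cite{MY}, this gives functions on $\G$ that resemble the Cantor staircase. We then build from them a metric for which most distances are dyadic rationals with small denominators.

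The steps are as follows:
\begin{enumerate}
\item we prove that Gromov products oscillate on a set of controlled measure (Section \ref{sec.boundary});
\item we deduce a pole-free region and the two counting theorems (Sections \ref{sec.count} and \ref{sec.cat}); and
\item we construct metrics with large errors (Section \ref{sec.sharp}).
\end{enumerate}

\section{Boundaries and conformal dimension}\label{sec.boundary}

\subsection{Preliminaries}
From now on $\G$ is not virtually free. The letters $c,C$ denote positive constants that may change from line to line. We use the Morse lemma and tree approximation freely \cite{GH}.

Fix a strongly hyperbolic metric $d$ and put $q(x,y)=e^{-(x|y)}$. By \eqref{eq.sh}, $d$ is Gromov hyperbolic, $q$ extends continuously to $\bG=\G\cup\dG$, and \eqref{eq.sh} holds on $\bG$. The formula
\[
D(\xi,\xi')=\sup_{z\in\bG}|q(z,\xi)-q(z,\xi')|
\]
defines a visual metric on $\dG$ with $q\le D\le Lq$. For $g\in\G$ and $y\in\bG$ let $\beta(g,y)=|g|-2(g^{-1}|y)$. This equals $|gy|-|y|$ when $y\in\G$. We have
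\begin{equation}\label{eq.mobius}
(g|gy)=|g|-(g^{-1}|y),\qquad q(gy,gy')=e^{-(\beta(g,y)+\beta(g,y'))/2}\,q(y,y').
\end{equation}
We need three standard facts \cite{BS,Coo,BHM}.
\begin{enumerate}
\item[(P1)] The metric $d$ is roughly geodesic. In particular, for $x\in\bG$ and $0\le t\le|x|$ with $t$ finite, there is $g\in\G$ with $|g|=t+O(1)$ and $(g|x)=t+O(1)$.
\item[(P2)] We have $ce^{hT}\le N(T)\le Ce^{hT}$ for $T\ge0$.
\item[(P3)] There is a probability measure $\mu$ on $\dG$ with $cr^h\le\mu(B(\xi,r))\le Cr^h$ for $0<r\le1$, such that $\int f(gy)e^{-h\beta(g,y)}\,d\mu(y)=\int f\,d\mu$ for all $g\in\G$ and continuous $f$.
\end{enumerate}
The identity in (P3) is exact because $\beta(g,\cdot)$ is continuous on $\bG$; see also \cite{NS}.

\subsection{Combinatorial modulus}
Equip $\dG$ with a visual metric and fix sufficiently large constants $\lambda$ and $a$. For $n\ge0$ let $Z_n$ be a maximal $a^{-n}$-separated set. A \emph{path} in $Z_n$ is a finite sequence in which the balls of radius $\lambda a^{-n}$ about consecutive points meet. For $x\in Z_n$, a function $\rho:Z_{n+k}\to[0,\infty)$ is \emph{admissible} if its sum is at least $1$ over the vertex set of every path from $B(x,a^{-n})$ to the complement of $B(x,2a^{-n})$. Put
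\[
M_p(k)=\sup_{n}\ \sup_{x\in Z_n}\ \min_{\rho\text{ admissible}}\ \sum_{y\in Z_{n+k}}\rho(y)^p .
\]
The next result holds for all compact, doubling, uniformly perfect metric spaces. It is due to Carrasco Piaggio \cite{Car} and, independently, to Keith and Kleiner; see also \cite{Mur}.

\begin{proposition}\label{prop.car}
We have $\liminf_k M_p(k)>0$ if $0<p<Q$, and $\liminf_k M_p(k)=0$ if $p>Q$.
\end{proposition}

We first apply it to $D$. An \emph{$\epsilon$-chain} is a finite sequence in $\dG$ whose consecutive points are at distance at most $\epsilon$.

\begin{lemma}\label{lem.chain}
There is $\delta_0>0$ with the following property. Given $0<p<Q$ and $\tau>0$, there is $c>0$ such that, for all small $\epsilon$, the following holds. If every $\epsilon$-chain of diameter at least $\delta_0$ contains at least $\tau/\epsilon$ distinct points of a set $E\subset\dG$, then the $\epsilon$-neighbourhood $E_\epsilon$ satisfies $\mu(E_\epsilon)\ge c\epsilon^{h-p}$.
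\end{lemma}

\begin{proof}
Let $x\in Z_n$ and choose $g$ by (P1) with $t=n\log a$. On $B=B(x,3a^{-n})$ we have $\beta(g^{-1},\cdot)=-t+O(1)$. By \eqref{eq.mobius}, $g^{-1}$ multiplies distances in $B$ by $a^n$, up to a uniform factor $C_0$. Put $\delta_0=1/C_0$ and let $k$ be least with $2\lambda C_0a^{-k}\le\epsilon$.

Take a path in $Z_{n+k}$ that starts in $B(x,a^{-n})$, and stop it when it first leaves $B(x,2a^{-n})$. For small $\epsilon$ it lies in $B$, and $g^{-1}$ sends it to an $\epsilon$-chain of diameter at least $\delta_0$. Hence $\epsilon/\tau$ times the indicator function of $Z_{n+k}\cap B\cap gE$ is admissible. The image of this set under $g^{-1}$ is a $c\epsilon$-separated subset of $E$. By (P3) it has at most $C\epsilon^{-h}\mu(E_\epsilon)$ points. Thus $M_p(k)\le C\epsilon^{p-h}\mu(E_\epsilon)$, and Proposition \ref{prop.car} completes the proof.
\end{proof}

\subsection{Oscillation of Gromov products}
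Choose $\Delta>0$ such that for every $\xi\in\dG$ there is $\xi'\in\dG$ with $q(\xi,\xi')\ge\Delta$. Fix $r>0$ with $100Lr\le\min(\delta_0,\Delta/100)$, and a finite set $\Xi\subset\dG$ whose open $r$-balls cover $\dG$. For $\xi\in\Xi$ define
\begin{gather*}
U_\xi=\{z\in\bG:q(z,\xi)<r/(100L)\},\qquad U'_\xi=\{z\in\bG:q(z,\xi')<r/(100L)\},\\
V_\xi=\{y\in\dG:r/2\le q(\xi,y)\le11r\}.
\end{gather*}
For $z\in U_\xi$, $z'\in U'_\xi$ and $y\in V_\xi$, inequality \eqref{eq.sh} gives
\begin{equation}\label{eq.UV}
|q(z,y)-q(\xi,y)|\le r/100,\qquad |q(z',y)-q(\xi',\xi)|\le\Delta/100 .
\end{equation}

\begin{proposition}\label{prop.osc}
Let $0<p<Q$ and $\Phi(b)=\min(b^2,|b|^{p-h})$. There is $c>0$ such that for every real $b\ne0$ there is $\xi\in\Xi$ with
\[
\int_{V_\xi}\bigl|e^{2ib((z|y)-(z'|y))}-e^{i\theta}\bigr|^2\,d\mu(y)\ge c\,\Phi(b)
\]
for all $z\in U_\xi$, $z'\in U'_\xi$ and $\theta\in\mathbb R$.
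\end{proposition}

\begin{proof}
It is enough to treat large $|b|$. Indeed, the inequality $|e^{inx}-e^{in\theta}|\le n|e^{ix}-e^{i\theta}|$ lets us pass from $nb$ to $b$ at the cost of a factor $n^{-2}$.

For each $\xi\in\Xi$ choose $z_\xi,z'_\xi,\theta_\xi$ arbitrarily. We show that the sum over $\xi$ of the resulting integrals is at least $c|b|^{p-h}$. The proposition then follows by taking the infimum in each summand.

Put $u_\xi(y)=2(z_\xi|y)-2(z'_\xi|y)=2\log\bigl(q(z'_\xi,y)/q(z_\xi,y)\bigr)$. By \eqref{eq.UV}, $u_\xi$ is $(10/r)$-Lipschitz on $V_\xi$. Let $\epsilon=r/(100|b|)$, so that $bu_\xi$ varies by at most $1/10$ between points of $V_\xi$ at distance at most $\epsilon$. Let $E^\xi$ be the set of $y\in\dG$ with $r\le q(\xi,y)\le10r$ for which $bu_\xi(y)-\theta_\xi$ is within $1/10$ of an odd multiple of $\pi$.

Consider an $\epsilon$-chain of diameter at least $\delta_0$, and choose $\xi\in\Xi$ within $r$ of its first point. Along the chain, $q(\xi,\cdot)$ starts below $r$, moves in steps of at most $\epsilon$, and reaches $\delta_0/(2L)>10r$. So some subchain stays in $\{r\le q(\xi,\cdot)\le10r\}$ and runs from $\{q(\xi,\cdot)\le2r\}$ to $\{q(\xi,\cdot)\ge9r\}$. By \eqref{eq.UV}, $u_\xi$ decreases by more than $1$ along it. It therefore contains at least $|b|/10$ distinct points of $E^\xi$.

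By Lemma \ref{lem.chain}, the $\epsilon$-neighbourhood of $\bigcup_\xi E^\xi$ has measure at least $c|b|^{p-h}$. The $\epsilon$-neighbourhood of $E^\xi$ lies in $V_\xi$, and the integrand for $\xi$ is at least $1$ there.
\end{proof}

\section{Counting for groups}\label{sec.count}

\subsection{The operators $\Lc_s$}
We fix a large constant $A$. For a parameter $R>2A$ put
\[
S=\{g\in\G: R-A\le|g|\le R+A\}.
\]
All constants in this section are independent of $R$. We take $A$ large enough for the following to hold.
\begin{enumerate}
\item[(A1)] If $x\in\bG$ and $|x|\ge R$, then some $g\in S$ has $(g|x)\ge|g|-A$.
\item[(A2)] We have $\mu\{y:(z|y)\le A\}\ge1/2$ for all $z\in\bG$. Also $(z|y)\le A$ for $z\in U_\xi\cup U'_\xi$ and $y\in V_\xi$.
\item[(A3)] If $U$ is one of the sets $U_\xi,U'_\xi$ and $x\in\dG$, then some $g\in S$ has $(g|x)\ge R-A$ and $g^{-1}\in U$.
\end{enumerate}
The first two conditions follow from (P1), (P3) and \eqref{eq.UV}. For the third, the action on $\dG$ is minimal, so finitely many translates $kU$ cover $\bG$. Take $g_0$ from (P1) with $t=R$, choose one of these $k$ with $g_0^{-1}\in kU$, and put $g=g_0k$.

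Let $\phi(t)=\min(1,\max(0,A+1-t))$. For $g\in S$ and $x\in\bG$ define
\begin{equation}\label{eq.w}
w(g,x)=\frac{\phi(|g|-(g|x))}{\max\bigl(1,\sum_{g'\in S}\phi(|g'|-(g'|x))\bigr)}.
\end{equation}
Then $\sum_gw(g,x)\le1$, with equality when $|x|\ge R$. By hyperbolicity, the elements $g'$ that contribute to the denominator form a set of bounded diameter.

Let $\mathcal B$ be the Banach space of functions $f:\bG\to\mathbb C$ for which
\[
[f]=\sup_{x\ne y}\frac{|f(x)-f(y)|}{q(x,y)^{1/2}}<\infty .
\]
Its norm is $\|f\|=\|f\|_1+[f]$, where $\|f\|_1=\int|f|\,d\mu$. Note that $\sup|f|\le\|f\|$. We write $s=\sigma+ib$ and always assume $|\sigma-h|\le1$.

\begin{definition}
Let $J_{g,s}(y)=w(g,gy)e^{-s\beta(g,y)}$. We define
\[
\Lc_sf(y)=\sum_{g\in S}J_{g,s}(y)f(gy),\qquad \Kc_sf(y)=\sum_{g\in S}J_{g,s}(y)f(g),\qquad \Ec_s=\Lc_s-\Kc_s .
\]
\end{definition}

These operators depend analytically on $s$, and $\Kc_s$ has finite rank. By (P3),
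\begin{equation}\label{eq.mass}
\int\Lc_hf\,d\mu=\int f\,d\mu .
\end{equation}
We abbreviate $\epsilon_f=e^{-R/2}[f]$ and $m(f)=e^{-hR}\sum_{g\in S}|f(g)|$.

\begin{lemma}\label{lem.split}
For $f\in\mathcal B$ we have $m(f)\le C(\|f\|_1+\epsilon_f)$, and
\[
\|\Kc_sf\|\le C(1+|b|)e^{(h-\sigma)R}m(f),\qquad \|\Ec_sf\|\le C(1+|b|)e^{(h-\sigma)R}\epsilon_f .
\]
\end{lemma}

\begin{proof}
The function $J_{g,s}$ vanishes outside $Y_g=\{y:(g^{-1}|y)\le A+1\}$. For $y,y'\in Y_g$, \eqref{eq.mobius} gives
\begin{equation}\label{eq.contract}
\beta(g,y)=R+O(1),\qquad q(g,gy)\le Ce^{-R},\qquad q(gy,gy')\le Ce^{-R}q(y,y').
\end{equation}
By (P3) and (A2), $\int w(g,\cdot)\,d\mu=\int J_{g,h}\,d\mu\ge ce^{-hR}$. Also $|f(g)|\le|f(x)|+C\epsilon_f$ whenever $w(g,x)>0$. Multiplying by $w(g,x)$, integrating and summing over $g$ gives the bound for $m(f)$.

By \eqref{eq.sh}, the functions $y\mapsto\phi((z|y))$ are Lipschitz with respect to $q$, uniformly in $z$. The function $y\mapsto w(g,gy)$ is formed from boundedly many functions $\phi((g'^{-1}|ky))$, where $k=g'^{-1}g$ has bounded length. So it too is uniformly Lipschitz. It follows that
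\[
|J_{g,s}|\le Ce^{-\sigma R},\qquad |J_{g,s}(y)-J_{g,s}(y')|\le C(1+|b|)e^{-\sigma R}q(y,y').
\]
As $\#S\le Ce^{hR}$, this bounds $\Kc_s$. For $\Ec_s$ we use \eqref{eq.contract} as well. On $Y_g$ it shows that the function $f(gy)-f(g)$ has both supremum and H\"older seminorm at most $C\epsilon_f$.
\end{proof}

The next result is where the conformal dimension enters. Let $p$ and $\Phi$ be as in Proposition \ref{prop.osc}.

\begin{proposition}\label{prop.gap}
There is $C_1$ with the following property. Let $b\ne0$, define $R$ by $e^{R/4}=C_1(1+|b|)/\Phi(b)$, and suppose that $|\sigma-h|\le\Phi(b)/(C_1R)$. Then $I-\Lc_s$ is invertible and $\|(I-\Lc_s)^{-1}\|\le Ce^{R/4}/\Phi(b)$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq.L1}
\|\Lc_{h+ib}f\|_1\le(1-c\,\Phi(b))\|f\|_1+C\epsilon_f .
\end{equation}
By \eqref{eq.mass} and $\Phi\le1$, we may assume that $\epsilon_f$ is less than a small fixed multiple of $\|f\|_1$.

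Take $\xi$ from Proposition \ref{prop.osc}. Let $S_1$ and $S_2$ be the sets of $g\in S$ with $g^{-1}\in U_\xi$ and $g^{-1}\in U'_\xi$ respectively. By (A3), for each $j$ the sets $\{x\in\dG:(g|x)\ge R-A\}$ with $g\in S_j$ cover $\dG$. Each has measure at most $Ce^{-hR}$, and $|f|\le|f(g)|+C\epsilon_f$ on it. Together with Lemma \ref{lem.split} this gives
\begin{equation}\label{eq.mj}
e^{-hR}\sum_{g\in S_j}|f(g)|\ge c\|f\|_1\quad(j=1,2),\qquad m(f)\le C\|f\|_1 .
\end{equation}

For numbers $r_g\ge0$, not all zero, and real $\theta_g$, expanding the squares gives
\[
\sum_gr_g-\Bigl|\sum_gr_ge^{i\theta_g}\Bigr|\ge\frac{1}{4\sum_gr_g}\sum_{g,g'}r_gr_{g'}\bigl|e^{i\theta_g}-e^{i\theta_{g'}}\bigr|^2 .
\]
Apply this to $r_ge^{i\theta_g}=J_{g,h+ib}(y)f(g)$. Here $\theta_g$ is $2b(g^{-1}|y)$ plus a constant independent of $y$, and $\sum r_g\le Cm(f)$. For $y\in V_\xi$ and $g\in S_1\cup S_2$, condition (A2) gives $r_g\ge ce^{-hR}|f(g)|$. We keep only the pairs in $S_1\times S_2$ and integrate over $V_\xi$. Proposition \ref{prop.osc} and \eqref{eq.mj} give
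\[
\int\Kc_h|f|\,d\mu-\|\Kc_{h+ib}f\|_1\ge c\,\Phi(b)\|f\|_1 .
\]
Replacing $\Kc$ by $\Lc$ changes each term on the left by at most $C\epsilon_f$, by \eqref{eq.contract}. Now \eqref{eq.mass} yields \eqref{eq.L1}.

When $R|\sigma-h|\le1$ we have $|J_{g,s}-J_{g,h+ib}|\le CR|\sigma-h|J_{g,h}$. Using Lemma \ref{lem.split} for the second line, we obtain
\begin{align*}
\|\Lc_sf\|_1&\le\bigl(1-c\,\Phi(b)+CR|\sigma-h|\bigr)\|f\|_1+Ce^{-R/2}[f],\\
[\Lc_sf]&\le C(1+|b|)\bigl(\|f\|_1+e^{-R/2}[f]\bigr).
\end{align*}
If $C_1$ is large, $\Lc_s$ therefore has norm at most $1-c\,\Phi(b)/2$ with respect to the equivalent norm $\|f\|_1+e^{-R/4}[f]$. Summing the Neumann series finishes the proof.
\end{proof}

\subsection{Poincar\'e series}
We call $F:\bG\times\bG\to\mathbb C$ \emph{Lipschitz} if there is $K$ such that $|F|\le K$ and $F$ is $K$-Lipschitz with respect to $q$ in each variable separately. The least such $K$ is denoted by $\|F\|_{\rm Lip}$. For $\sigma>h$ put
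\[
\eta_F(s)=\sum_{x\in\G}F(x,x^{-1})e^{-s|x|}.
\]
We regard $F\mapsto\eta_F(s)$ as a function of $s$ with values in the dual of the space of Lipschitz functions.

\begin{proposition}\label{prop.eta}
The series $\eta_F$ extends meromorphically to $\sigma>h-1/2$. For every $\kappa>h-Q$ there are $c,C>0$ such that its only pole in
\[
\Omega=\{h-c(1+|b|)^{-\kappa}\le\sigma\le h+1\}
\]
is at $s=h$ and is at most simple. Moreover, $|\eta_F(s)|\le C|b|^C\|F\|_{\rm Lip}$ for $s\in\Omega$ with $|b|\ge1$.
\end{proposition}

\begin{proof}
Suppose that $\sigma>h$ and that $I-\Lc_s$ is invertible. Put $H(\cdot,z)=(I-\Lc_s)^{-1}F(\cdot,z)$, a bounded function of two variables. For $y\in\G$ we have
\[
F(y,y^{-1})e^{-s|y|}=H(y,y^{-1})e^{-s|y|}-\sum_{g\in S}w(g,gy)H(gy,y^{-1})e^{-s|gy|}.
\]
Sum over $y$ and substitute $x=gy$ in the last term. This gives
\begin{equation}\label{eq.resolvent}
\eta_F(s)=\sum_{x\in\G}e^{-s|x|}\bigl((I-\Lc_s)^{-1}F_x\bigr)(x),\qquad F_x=F(\cdot,x^{-1})-\sum_{g\in S}w(g,x)F(\cdot,x^{-1}g).
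\end{equation}
The function $F(\cdot,z)-F(\cdot,z')$ varies by at most $2\|F\|_{\rm Lip}\min(q(y,y'),q(z,z'))$ between $y$ and $y'$. So its norm in $\mathcal B$ is at most $3\|F\|_{\rm Lip}\,q(z,z')^{1/2}$. Also $q(x^{-1},x^{-1}g)\le e^{|g|-|x|}$, and the weights sum to $1$ when $|x|\ge R$. Hence
\[
\|F_x\|\le Ce^{(R-|x|)/2}\|F\|_{\rm Lip}\qquad\text{for all }x\in\G .
\]
Thus the series in \eqref{eq.resolvent} converges locally uniformly on the set where $\sigma>h-1/2$ and the inverse exists.

Take a compact rectangle in $\{h-1/2<\sigma\le h+1\}$ that contains $h+1$. By Lemma \ref{lem.split} we can choose $R$ so that $\|\Ec_s\|\le1/2$ on it and $\|\Lc_{h+1}\|\le1/2$. Since $\Kc_s$ has finite rank, the analytic Fredholm theorem shows that $(I-\Lc_s)^{-1}$ is meromorphic there. This gives the extension.

Now choose $0<p<Q$ with $h-p<\kappa$. For $b\ne0$ we use \eqref{eq.resolvent} with the value of $R$ from Proposition \ref{prop.gap}. It shows that $\eta_F$ is analytic near the segment $|\sigma-h|\le\Phi(b)/(C_1R)$ at height $b$, and bounded on it by $Ce^{R}\|F\|_{\rm Lip}/\Phi(b)$. For $|b|\ge1$ this bound is polynomial in $|b|$, and the segment has half-length at least $c|b|^{-\kappa}$. To the right of the segment we use the bound $|\eta_F(s)|\le C\|F\|_{\rm Lip}/(\sigma-h)$, which follows from (P2). The same bound shows that the pole at $h$ is at most simple. Finally, decreasing $c$ removes from $\Omega$ the finitely many other poles with $|b|\le1$.
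\end{proof}

\subsection{Deducing the error term}
We use the following standard smoothing argument.

\begin{lemma}\label{lem.tauber}
Let $\Psi$ be non-decreasing and zero on $(-\infty,0)$, and suppose that $f(s)=\int e^{-sT}d\Psi(T)$ converges for $\sigma>h$. Suppose that $f(s)-r_0/(s-h)$ is analytic near $\Omega$ and has polynomial growth in $\Omega$. Then $\Psi(T)=r_0e^{hT}/h+O(e^{hT}T^{-\alpha})$ for all $0<\alpha<1/\kappa$.
\end{lemma}

\begin{proof}
We may assume that $c<h$ in the definition of $\Omega$. Let $\varphi\ge0$ be smooth, supported in $[-1,1]$ and of integral $1$, and put $\hat\varphi(s)=\int e^{su}\varphi(u)\,du$. For $0<\delta\le1$,
\[
\Psi_\delta(T):=\int\Psi(T+\delta u)\varphi(u)\,du=\frac1{2\pi i}\int_{\sigma=h+1}f(s)\hat\varphi(\delta s)e^{sT}\,\frac{ds}s .
\]
In $\Omega$ we have $|\hat\varphi(\delta s)|\le C_n(1+\delta|b|)^{-n}$ for every $n$. Move the contour to the left boundary of $\Omega$. The residue is $r_0e^{hT}(1+O(\delta))/h$.

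Take $\delta=T^{-\alpha}$ and $\alpha<\alpha'<1/\kappa$. Where $|b|\le T^{\alpha'}$, the new contour has $|e^{sT}|\le e^{hT}\exp(-cT^{1-\alpha'\kappa})$. Where $|b|>T^{\alpha'}$ we have $\delta|b|\ge|b|^{1-\alpha/\alpha'}$. So the new integral is $O(e^{hT}T^{-n})$ for every $n$. The same estimates hold at $T\pm\delta$, and $\Psi_\delta(T-\delta)\le\Psi(T)\le\Psi_\delta(T+\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.count}]
Given $0<\alpha<1/(h-Q)$, choose $\kappa$ with $h-Q<\kappa<1/\alpha$. Apply Proposition \ref{prop.eta} with $F=1$, and then Lemma \ref{lem.tauber} with $\Psi=N$. The leading constant is positive by (P2).
\end{proof}

\section{$\CAT$ spaces}\label{sec.cat}

\begin{proof}[Proof of Theorem \ref{thm.pgt}]
The group $\G$ is torsion-free and not free, so it is not virtually free. We identify it with an orbit in the universal cover $X$. The orbit metric is strongly hyperbolic \cite{NS}.

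Choose a compactly supported Lipschitz function $\psi\ge0$ on $X$ with $\sum_{g\in\G}\psi\circ g=1$. For $x,y\in\bG$ let $\chi(x,y)$ be the integral of $\psi$ along the geodesic from $x$ to $y$, with $\chi(x,x)=0$. It vanishes when $(x|y)$ is large. By comparison with the hyperbolic plane, if $(y|y')$ is large then the geodesics $[x,y]$ and $[x,y']$ are $O(q(y,y'))$ apart near the support of $\psi$. So $\chi$ is Lipschitz. Hence $F_s=\chi q^{-2s}$ is an analytic family of Lipschitz functions, with $\|F_s\|_{\rm Lip}\le C(1+|b|)$.

For $x\ne o$ let $x^\pm$ be its fixed points, $\ell(x)$ its translation length, and $\ell_0(x)$ the translation length of its primitive root. This root generates the centraliser of $x$. Unfolding the integral of $\sum\psi\circ g$ over one period of the axis therefore gives
\[
Z(s):=\sum_{[x]\ne[o]}\ell_0(x)e^{-s\ell(x)}=\sum_{x\ne o}\chi(x^+,x^-)e^{-s\ell(x)},
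\]
where the first sum is over conjugacy classes.

Suppose that $|x|$ is large and that $\chi(x^+,x^-)$ or $\chi(x,x^{-1})$ is non-zero. Then the axis of $x$ passes within bounded distance of $o$, and so $q(x^{\pm1},x^\pm)\le Ce^{-|x|}$. Consequently $\chi(x^+,x^-)=\chi(x,x^{-1})+O(e^{-|x|})$, and
\[
\ell(x)=\beta(x,x^+)=|x|-2(x^{-1}|x)+O(e^{-|x|}).
\]
The terms of $Z(s)$ and $\eta_{F_s}(s)$ thus differ by $O((1+|b|)e^{-(\sigma+1)|x|})$. So $Z(s)-\eta_{F_s}(s)$ is analytic and $O(1+|b|)$ for $\sigma\ge h-1/2$. Proposition \ref{prop.eta} and Lemma \ref{lem.tauber} give
\[
\sum_{[x]\ne[o],\ \ell(x)\le T}\ell_0(x)=r_0e^{hT}/h+O(e^{hT}T^{-\alpha})
\]
for some $r_0$. The non-primitive classes contribute $O(Te^{hT/2})$. Partial summation now gives $\pi(T)=r_0\mathrm{Li}(e^{hT})+O(e^{hT}T^{-1-\alpha})$. The length spectrum is non-arithmetic \cite{GMM,Can}, so $\pi(T)\sim e^{hT}/hT$ by \cite[Chapter 5]{Rob}. Hence $r_0=1$.
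\end{proof}

\section{Metrics with large error terms}\label{sec.sharp}

Fix a word metric $d_w$ whose four-point hyperbolicity constant is an integer $\delta\ge1$. In this section geodesics are word geodesics. Lengths and Gromov products carry the index of the metric they refer to, and $B_K$ is the word ball of radius $K$ about $o$.

We also fix $p>Q$ and an element $\gamma$ of infinite order. There is a constant $K$ with the following property. Given $k\in\G$ and $l>0$, if $(x,y)$ is close enough to $(k\gamma^-,k\gamma^+)$ in $\bG\times\bG$, then every geodesic $[x,y]$ has a subsegment of length $l$ in the $K$-neighbourhood of $k\langle\gamma\rangle$.

\subsection{A weighted word metric}

\begin{lemma}\label{lem.weights}
For every $\eta>0$ there are an integer $m\ge3\delta$ and a function $\rho:\G\to[0,\infty)$, supported on $W=\{g:m\le|g|_w\le m+8\delta\}$, such that:
\begin{enumerate}[(i)]
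\item $\sum\rho^p\le\eta$;
\item $\sum_{i=1}^l\rho(g_i)\ge1$ whenever $g_0,\dots,g_l\in W$ satisfy $d_w(g_i,g_{i+1})\le6\delta$ and $(g_0|g_l)^w\le\delta$; and
\item $\rho$ vanishes on $B_{K+10\delta}\langle\gamma\rangle B_{K+10\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Proposition \ref{prop.car} to a visual metric comparable to $e^{-\epsilon_0(\cdot|\cdot)^w}$. For each $g$ choose $\xi(g)\in\dG$ with $(g|\xi(g))^w\ge|g|_w-C$. Fix $n$ so that, for all large $m$, the points $\xi(g_0)$ and $\xi(g_l)$ in (ii) are at least $10a^{-n}$ apart.

Given a large $k$, choose $m$ with $e^{-\epsilon_0m}$ comparable to $a^{-n-k}$, and large enough that consecutive points $\xi(g_i)$ are within $a^{-n-k}$ of each other. Let $\zeta(g)$ be a point of $Z_{n+k}$ nearest to $\xi(g)$. The fibres of $\zeta:W\to Z_{n+k}$ have cardinality bounded independently of $k$. Each sequence in (ii) is sent to a path from $B(x,a^{-n})$ to the complement of $B(x,2a^{-n})$, for some $x\in Z_n$.

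Let $\rho_x$ be an optimal admissible function for $x$, and put $\rho'=2\sum_{x\in Z_n}\rho_x\circ\zeta$. Then $\sum\rho'^p\le CM_p(k)$, and $\rho'$ has sum at least $2$ over the set $\{g_0,\dots,g_l\}$. Since $|\gamma^j|_w=c|j|+O(1)$, the set in (iii) meets $W$ in a number of points bounded independently of $m$. Let $\rho$ vanish at these points and equal $\rho'$ on the rest of $W$. Discarding them and $g_0$ reduces the sum by at most $CM_p(k)^{1/p}$. As $p>Q$, we can choose $k$ with $M_p(k)$ as small as we like.
\end{proof}

Write $B=B_{6\delta}$. For $g\in W$ put
\[
\bar\rho(g)=(\eta/\#W)^{1/p}+4\,\#B\cdot\max\{\rho(g'):g'\in BgB\cup Bg^{-1}B\}.
\]
Then $\bar\rho(g)=\bar\rho(g^{-1})>0$ and $\sum_W\bar\rho^p\le C\eta$, where $C$ is independent of $\eta$ and $m$. We fix $\eta$ so that this sum is less than $1$. From now on constants may depend on $m$ and $\rho$.

The set $W$ generates $\G$. Let $d_0$ be the weighted word metric in which $g\in W$ has length $-\log\bar\rho(g)$. Then
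\begin{equation}\label{eq.d0}
\sum_{x\in\G}e^{-p|x|_0}<\infty,\qquad\text{and}\qquad \bar\rho(g)e^{-|x|_0}\le e^{-|xg|_0}\quad\text{for }x\in\G,\ g\in W .
\end{equation}
By the Morse lemma, $d_0$ is additive along word geodesics up to a bounded error.

\subsection{Staircase functions}
We say that a geodesic is \emph{marked} if it has a subsegment of length $2m$ in the $K$-neighbourhood of a coset $k\langle\gamma\rangle$.

\begin{definition}
A function $u$ from $\G$ to the non-negative dyadic rationals is a \emph{staircase function} if there is $C$ such that:
\begin{enumerate}
\item[(S1)] $|u(x)-u(y)|\le Ce^{-(x|y)^0}$ for all $x,y$;
\item[(S2)] the denominator of $u(z)$ is at most $Ce^{|z|_0}$ for all $z$; and
\item[(S3)] if a geodesic $[o,z]$ has a subsegment $[x,y]$ of length $2m$ in the $(K+4\delta)$-neighbourhood of a coset of $\langle\gamma\rangle$, and $|x|_w\ge C$, then the denominator of $u(z)$ is at most $Ce^{|y|_0}$.
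\end{enumerate}
\end{definition}

\begin{proposition}\label{prop.stair}
Every continuous $f:\bG\to[0,\infty)$ is a uniform limit on $\G$ of staircase functions that vanish outside any prescribed neighbourhood of the support of $f$.
\end{proposition}

\begin{proof}
Call $\{x:|x|_w=nm\}$ \emph{level} $n$. Two points of a level are \emph{adjacent} if they are within word distance $6\delta$. A point $x$ of level $n$ is a \emph{parent} of a point $y$ of level $n+1$ if $d_w(x,y)\le m+2\delta$, that is, if $(x|y)^w\ge nm-\delta$. If $x,x'$ are parents of adjacent or equal points, then $(x|x')^w\ge nm-3\delta$, so $x$ and $x'$ are adjacent. By induction, the same holds for ancestors in any given level.

\smallskip\noindent\emph{Step 1: interpolation weights.}
For $x$ of level $n$ and $y$ of level $n+1$ put
\[
\varphi_x(y)=\max\Bigl(0,\ 1-\inf\sum_{i=1}^l\rho(x^{-1}y_i)\Bigr).
\]
The infimum is over sequences $y_0,\dots,y_l=y$ of successively adjacent points of level $n+1$ with $d_w(x,y_0)=m$. Thus $\varphi_x(y)=1$ if $x$ lies on a geodesic $[o,y]$.

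We claim that $\varphi_x(y)=0$ unless $x$ is a parent of $y$. Otherwise, stop such a sequence at the first $y_j$ with $d_w(x,y_j)>m+2\delta$. Then $x^{-1}y_i\in W$ for $i\le j$. We have $(o|y_0)^w_x=0$ and $(o|y_j)^w_x>\delta$, so $(y_0|y_j)^w_x\le\delta$. Lemma \ref{lem.weights}(ii) proves the claim.

Let $P(y,x)=\varphi_x(y)/\sum_{x'}\varphi_{x'}(y)$. Suppose that $y,y'$ are adjacent and that $x$ is the point of level $n$ on a geodesic $[o,y]$. Then
\[
|\varphi_{x'}(y)-\varphi_{x'}(y')|\le\max\bigl(\rho(x'^{-1}y),\rho(x'^{-1}y')\bigr),
\]
and the left side vanishes unless $x'\in xB$. The normalising sums are at least $1$, so
\begin{equation}\label{eq.P}
\sum_{x'}|P(y,x')-P(y',x')|\le2\,\#B\max_{Bx^{-1}yB}\rho\le\tfrac12\bar\rho(x^{-1}y).
\end{equation}

\smallskip\noindent\emph{Step 2: the construction.}
Choose a large $n_0$. On the finite set $B_{n_0m}$ let $u$ be a close dyadic approximation to $f$ with $0\le u\le f$. Suppose that $u$ is defined on level $n\ge n_0$, and let $y$ have level $n+1$. If $u$ is constant on the support of $P(y,\cdot)$, let $u(y)$ be that constant. Otherwise let $u(y)$ be $\sum_xP(y,x)u(x)$ rounded down to a multiple of $2^{-j}$, where $j$ is least such that $2^j\ge e^{|x|_0}$ for all $x$ in this support. In both cases $u(y)$ depends only on the vector $P(y,\cdot)$. Finally, if $nm<|z|_w<(n+1)m$, let $u(z)$ be the value at the point of level $n$ on some geodesic $[o,z]$.

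Up to rounding errors, $u(z)$ is an average of the values of $f$ at ancestors of level $n_0$. It is zero if these values all vanish. As $n_0\to\infty$ these ancestors become uniformly close to $z$ in $\bG$, and the total rounding error tends to zero. This gives the approximation and the claim about supports.

\smallskip\noindent\emph{Step 3: the three properties.}
We prove by induction that $|u(y)-u(y')|\le C_2e^{-|y|_0}$ for adjacent points of level at least $n_0$. This holds on level $n_0$ if $C_2$ is large. For the inductive step, take $x$ as in \eqref{eq.P}. The rounding errors at $y$ and $y'$ total at most $C_3e^{-|y|_0}$, where $C_3$ is independent of $C_2$. Every parent of $y$ or $y'$ is adjacent to $x$. So \eqref{eq.P} and \eqref{eq.d0} give
\begin{align*}
|u(y)-u(y')|&\le\sum_{x'}|P(y,x')-P(y',x')|\,|u(x')-u(x)|+C_3e^{-|y|_0}\\
&\le(C_2/2+C_3)e^{-|y|_0}.
\end{align*}
The induction closes if $C_2\ge2C_3$.

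It follows that $|u(y)-u(x)|\le Ce^{-|x|_0}$ when $x$ is a parent of $y$. Given two points $z,z'$, geodesics $[o,z]$ and $[o,z']$ pass through adjacent points of level $\lfloor(z|z')^w/m\rfloor$. Summing a geometric series along each geodesic proves (S1).

Each value of $u$ outside $B_{n_0m}$ was either assigned on level $n_0$ or obtained by rounding at a point within bounded distance of $[o,z]$. This gives (S2).

The subsegment in (S3) contains points $x_1,y_1$ of consecutive levels beyond $n_0$. By Lemma \ref{lem.weights}(iii), $\rho$ vanishes on $Bx_1^{-1}y_1B$. So by \eqref{eq.P} every $y'$ adjacent to $y_1$ has $P(y',\cdot)=P(y_1,\cdot)$, and hence $u(y')=u(y_1)$. All the ancestors in that level which determine $u(z)$ are adjacent to $y_1$. Thus $u(z)=u(y_1)$, and (S3) follows from (S2).
\end{proof}

\subsection{Lengths as local sums}
A \emph{kernel} is a continuous symmetric function $F:\bG\times\bG\to[0,\infty)$ whose support misses the diagonal of $\dG$. For $x,y\in\G$ put
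\[
\Sigma F(x,y)=\sum_{k\in\G}F(k^{-1}x,k^{-1}y).
\]
This is symmetric and left-invariant. Only those $k$ within bounded distance of $[x,y]$ contribute.

\begin{lemma}\label{lem.kernel}
For every $\epsilon>0$ there are a kernel $F$ and $C>0$ with $|\Sigma F-d_0|\le\epsilon d_0+C$.
\end{lemma}

\begin{proof}
In this proof, Gromov products and the functions $\phi$ and $w$ refer to an auxiliary strongly hyperbolic metric $\hat d$, which exists by \cite{NS}. For $x,y\in\bG$ put
\[
\psi_k(t)=\phi\bigl((x|y)_k\bigr)\,\phi\bigl(|t-(k|y)+(k|x)|\bigr),\qquad
\chi(x,y)=\int_{\mathbb R}\frac{\psi_o(t)}{\max(1,\sum_k\psi_k(t))}\,dt .
\]
If $\psi_o(t)\psi_k(t)>0$, then $k$ lies in a fixed finite set. So $\chi$ is continuous. Let $v(y)=R^{-1}\sum_gw(g,y)|g|_0$, with $w$ as in \eqref{eq.w}. This is continuous, and bounded independently of $R$. Put $G(x,y)=\chi(x,y)v(y)$.

Let $x,y\in\G$ and $\ell=\hat d(x,y)$, and let $(x_t)_{0\le t\le\ell}$ be a rough $\hat d$-geodesic from $x$ to $y$. The quantity $(k|y)-(k|x)$ differs from $(k|y)_x$ by a constant independent of $k$. After translating $t$ by this constant we have
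\[
\chi(k^{-1}x,k^{-1}y)=\int\frac{\psi_k(t)}{\max(1,\sum_{k'}\psi_{k'}(t))}\,dt .
\]
If $A$ is large, these integrands sum to $1$ for $t\in[0,\ell]$, and the one indexed by $k$ vanishes there unless $k$ is within bounded distance of $x_t$. Values of $t$ outside $[0,\ell]$ contribute $O(1)$ in total.

For $k$ near $x_t$ and $t\le\ell-R-C$ we have $v(k^{-1}y)=R^{-1}(d_0(x_t,x_{t+R})+O(1))$. By the Morse lemma, $d_0(x_t,x_{t+R})=d_0(x,x_{t+R})-d_0(x,x_t)+O(1)$. Integrating in $t$ gives
\[
\Sigma G(x,y)=d_0(x,y)+O(\ell/R+R).
\]
Take $R$ large and $F(x,y)=(G(x,y)+G(y,x))/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.sharp}}
Given $h$ and $\alpha$, choose $p>Q$ and $0<\epsilon<1/4$ with
\begin{equation}\label{eq.choice}
(1-4\epsilon)^2h-p>1/\alpha ,
\end{equation}
and construct $d_0$ for this $p$. By Lemma \ref{lem.kernel} and rescaling, there is a kernel $F_1$ with
\[
(1-3\epsilon)d_0-C\le\Sigma F_1\le(1-2\epsilon)d_0+C .
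\]

\smallskip\noindent\emph{Step 1: raising the growth rate.}
Fix a compact symmetric neighbourhood $\mathcal N$ of the support of $F_1$ that misses the diagonal of $\dG$. It contains finitely many pairs $(k\gamma^\pm,k\gamma^\mp)$. Let $\omega:\bG\times\bG\to[0,1]$ be continuous, symmetric, and equal to $1$ near these pairs. By the choice of $K$, we can take its support so small that $\omega(x,y)>0$ forces every geodesic $[x,y]$ to be marked.

For $0<\theta\le1$ put $F_\theta=(1-(1-\theta)\omega)F_1$. Then $\Sigma F_\theta(x,y)=\Sigma F_1(x,y)$ if some geodesic $[x,y]$ is unmarked. Let $h(\theta)$ be the abscissa of convergence of $\sum_xe^{-s\Sigma F_\theta(o,x)}$. It is continuous in $\theta$, because $F_\theta\le F_{\theta'}\le(\theta'/\theta)F_\theta$ for $\theta\le\theta'$. By \eqref{eq.d0} and \eqref{eq.choice},
\[
h(1)\le p/(1-3\epsilon)<(1-\epsilon)h .
\]

On the other hand, $h(\theta)\to\infty$ as $\theta\to0$. To see this, choose $j_0$ and $\gamma'$ so that $\gamma^{j_0}$ and $\gamma'$ freely generate a quasiconvex subgroup. Consider the distinct elements
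\[
x=\gamma^{j_0j_1}\gamma'\cdots\gamma^{j_0j_n}\gamma',\qquad 1\le j_i\le1/\theta .
\]
These words are uniform quasigeodesics. So $\omega(k^{-1},k^{-1}x)=1$ for all but $O(n)$ of the $O(n/\theta)$ elements $k$ that contribute to $\Sigma F_\theta(o,x)$. Hence $\Sigma F_\theta(o,x)\le Cn$ with $C$ independent of $\theta$, and $h(\theta)\ge C^{-1}\log\lfloor1/\theta\rfloor$.

We may therefore fix $\theta$ with $h(\theta)=(1-\epsilon)h$.

\smallskip\noindent\emph{Step 2: the metric.}
Take a fine continuous partition of unity on $\bG$ and apply Proposition \ref{prop.stair} to its members. In this way we approximate $F_\theta$ uniformly by a finite sum
\[
F(x,y)=\sum_{i,j}c_{ij}u_i(x)u_j(y)
\]
supported in $\mathcal N$. Here the $u_i$ are staircase functions and the $c_{ij}=c_{ji}\ge0$ are dyadic rationals. The difference $|\Sigma F-\Sigma F_\theta|$ is at most an arbitrarily small multiple of $d_w+1$.

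By (S1), moving an endpoint a bounded distance changes $\Sigma F$ by a bounded amount. Likewise, if $z\in[x,y]$, then
\[
\Sigma F(x,y)=\Sigma F(x,z)+\Sigma F(z,y)+O(1),
\]
since the term indexed by $k$ contributes $O(e^{-d_0(k,z)})$ to the difference. Triangles are thin and $F\ge0$, so $\Sigma F$ satisfies the triangle inequality up to a constant. For a large integer $C_4$, the formula
\[
d(x,y)=\Sigma F(x,y)+C_4\qquad(x\ne y)
\]
therefore defines a left-invariant metric. It is additive along geodesics up to a bounded error. If the approximation is close enough, then $d$ is quasi-isometric to $d_w$, its growth rate $h'$ lies in $[(1-2\epsilon)h,h]$, and
\begin{equation}\label{eq.compare}
d\le(1-\epsilon)d_0+C,\qquad d(x,y)\ge(1-4\epsilon)d_0(x,y)-C\ \text{ if some }[x,y]\text{ is unmarked}.
\end{equation}
Lengths and Gromov products without an index now refer to $d$.

\smallskip\noindent\emph{Step 3: strong hyperbolicity.}
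For both $d$ and $d_0$, the product $(x|y)_k$ is the distance from $k$ to $[x,y]$, up to a bounded error. So \eqref{eq.compare} gives $(x|y)^0_k\ge(1+\epsilon)(x|y)_k-C$.

Inequality \eqref{eq.sh} is immediate when $(x|y)-(z|x)$ and $(x|y)-(z|y)$ are both bounded above. By symmetry we may suppose that $t=(x|y)-(z|x)$ is large. Then $\{o,z\}$ and $\{x,y\}$ are disjoint, so $C_4$ cancels in the identity
\[
2(z|x)-2(z|y)=\sum_{k}\sum_{i,j}c_{ij}\bigl(u_i(k^{-1})-u_i(k^{-1}z)\bigr)\bigl(u_j(k^{-1}x)-u_j(k^{-1}y)\bigr).
\]
In the approximating tree for the four points, a bridge of $d$-length $t+O(1)$ separates $\{o,z\}$ from $\{x,y\}$. Only those $k$ near this tree contribute. If such a $k$ is at distance $l$ from the bridge, then $(o|z)_k+(x|y)_k=t+l+O(1)$. By (S1) its contribution is $O(e^{-(1+\epsilon)(t+l)})$. Summing over $k$ gives
\[
|(z|x)-(z|y)|\le Cte^{-(1+\epsilon)t}\le Ce^{-t}.
\]
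Multiplying by $e^{-(z|x)}$ proves \eqref{eq.sh}.

\smallskip\noindent\emph{Step 4: most lengths have small denominators.}
Fix a geodesic $[o,x]$ for each $x$, and a large constant $C_5$. Call $x$ \emph{$t$-bad} if this geodesic contains two non-overlapping unmarked subsegments, at most $2C_5$ apart, whose $d_0$-lengths total at least $t$. The subsegments may be single points.

Suppose that $x$ is not $t$-bad, and let $k$ contribute to $\Sigma F(o,x)$. Then $k$ is within bounded distance of a point $z\in[o,x]$. Move a distance $C_5$ from $z$ towards $x$, stopping at $x$ if necessary. From there take the longest unmarked subsegment towards $x$, and let $t_1$ be its $d_0$-length. Define $t_2$ in the same way towards $o$. Then $t_1+t_2<t$.

If the first subsegment ends at $x$, we apply (S2) to $u_j(k^{-1}x)$. If not, extending it by one edge makes it marked. The geodesic $[k,x]$ follows this extension within distance $4\delta$, so (S3) applies when $C_5$ is large. In both cases $u_j(k^{-1}x)$ has denominator at most $Ce^{t_1}$. Similarly $u_i(k^{-1})$ has denominator at most $Ce^{t_2}$. All the denominators are powers of $2$. Hence there is an integer $n_t\le Ce^t$ such that
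\begin{equation}\label{eq.lattice}
|x|\in n_t^{-1}\mathbb Z\qquad\text{whenever $x$ is not $t$-bad.}
\end{equation}

A $t$-bad element factors along its geodesic as $x_1y_1gy_2x_2$. Here $|g|_w\le2C_5$, the $y_i$ label unmarked geodesics, and $|y_1|_0+|y_2|_0\ge t$. By (P2), for given $y_1,g,y_2$ there are at most $CTe^{h'(T-|y_1|-|y_2|)}$ such elements with $|x|\le T$. Put $\kappa=(1-4\epsilon)h'-p$, so that $\kappa>1/\alpha$ by \eqref{eq.choice}. By \eqref{eq.compare} and \eqref{eq.d0}, the number of $t$-bad elements with $|x|\le T$ is at most
\[
CTe^{h'T}e^{-\kappa t}\Bigl(\sum_ye^{-p|y|_0}\Bigr)^2\le CTe^{h'T-\kappa t}.
\]

Take $t=\alpha\log T$. This number is then $o(e^{h'T})$. By (P2), for large $T$ there are at least $ce^{h'T}$ elements with $T-C\le|x|\le T$ that are not $t$-bad. By \eqref{eq.lattice} their lengths take at most $CT^\alpha$ values. So one of these values is taken at least $ce^{h'T}T^{-\alpha}$ times.

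Finally we multiply $d$ by $h'/h\le1$. This preserves \eqref{eq.sh} and makes the growth rate equal to $h$. \qed

\end{document}
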